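\documentclass[10pt,twoside]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\newcommand\Z{{\mathbb{Z}}}
\newcommand\Q{{\mathbb{Q}}}
\newcommand\R{{\mathbb{R}}}
\newcommand\LL{{\mathbb{L}}}
\newcommand\KK{{\mathcal{K}}}
\newcommand\Ktop{K^{\mathrm{top}}}

\title{Type I groupoids, spectral gaps and the assembly map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{19K35, 22A22 (Primary); 46L80, 22D25, 22E40 (Secondary)}
\keywords{groupoid, Baum--Connes conjecture, type I $C^*$-algebra, $K$-theory}

\begin{document}

\begin{abstract}
The Baum--Connes conjecture can fail for a locally compact Hausdorff groupoid whose $C^*$-algebra is nuclear, and even of type I. More precisely, every homomorphism between countable $\Z/2$-graded abelian groups is the assembly map, with trivial coefficients, of such a groupoid. The orbit space is Hausdorff, the orbits are compact, and every non-trivial isotropy group is a copy of one connected Lie group of dimension $8$. We also construct a type I groupoid whose assembly map is neither rationally injective nor rationally surjective, for every completion between the full and the reduced one.
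\end{abstract}

\maketitle

\section*{Introduction}
The assembly map $\mu\colon \Ktop_*(G)\to K_*(C^*_r(G))$ of a locally compact Hausdorff groupoid is an isomorphism when $G$ is amenable, by a theorem of Tu \cite{tu-moy}. If $G$ is \'etale, amenability is equivalent to nuclearity of $C^*_r(G)$ \cite{adr}. Beyond the \'etale case nuclearity is much weaker. It holds for instance for all connected Lie groups, and these satisfy the Baum--Connes conjecture too \cite{cen}. One may therefore ask whether a sufficiently well-behaved $C^*$-algebra forces $\mu$ to be an isomorphism.

The counterexamples in the literature do not decide this. The Hausdorff groupoids of Higson, Lafforgue and Skandalis \cite{hls} come from non-amenable discrete groups, and the $C^*$-algebras of their bundles of groups are not even exact \cite{wil}. The recent counterexamples without coefficients \cite{oa1,oa2} are discrete groups, so their $C^*$-algebras cannot be nuclear. As far as we know, no counterexample with a nuclear $C^*$-algebra was known. We show that the type I property, which is far stronger than nuclearity, puts no restriction at all on $\mu$.
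\par\bigskip

Section~\ref{sec:groupoid} attaches a Hausdorff groupoid $G_\tau$ to every continuous function $\tau\colon S\to[0,1]$. Over the set $U=\{\tau>0\}$ it is a family of pair groupoids of a compact manifold $SL_d(\R)/\Gamma$. As $\tau$ tends to $0$, the manifold shrinks to a point and its pair groupoid converges to a connected non-amenable Lie group.

In Section~\ref{sec:algebras} we prove that $C^*(G_\tau)$ is of type I, and we determine $C^*_r(G_\tau)$ when $d=3$. Section~\ref{sec:proper} describes the proper actions of $G_\tau$ and computes $\Ktop_*(G_\tau)$.

The two computations are compared in Section~\ref{sec:assembly}. For suitable $S$, the assembly map turns out to be the map $K^*(U)\to K^*(\overline U)$ given by extension by zero. This yields the main result, Theorem~\ref{thm:main}: \emph{every homomorphism between countable $\Z/2$-graded abelian groups is the assembly map of a Hausdorff groupoid whose full and reduced $C^*$-algebras are of type I}. With $d=7$ we obtain type I counterexamples which no change of completion can repair (Theorem~\ref{thm:full}).
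\par\medskip

Several ideas come from earlier work. The use of a spectral gap to produce $K$-theory classes which are invisible on a closed invariant set is the method of \cite{hls}. Pair groupoids of finite quotients replace the finite groups of \cite{hls} in \cite{afs}. The degeneration is a deformation to the normal cone \cite{hs,ds}, and it is a groupoid counterpart of Roe's warped cone of a foliation \cite{roe}. The projection onto the constant functions plays the same part as the ghost projection of Dru\c{t}u and Nowak \cite{dn}; see also \cite{ksv}. What is new is the passage to a limit which is a single connected Lie group. It removes the discrete groups and the ergodic actions which make the earlier algebras non-nuclear, and it keeps the spectral gap.
\par\medskip

Our starting point was Tu's study of non-Hausdorff groupoids \cite{tu04}; the relation is explained in Remark~\ref{rem:nonH}. We do not prove the bijectivity of $\mu$ for any class of non-Hausdorff groupoids, which is the problem raised there. Our examples have conical singularities, so they also say nothing about Lie groupoids or smooth foliations.

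\section{Preliminaries}
\subsection{Conventions}
Except in Remark~\ref{rem:nonH} and for some CW-complexes in Lemma~\ref{lem:realization}, spaces and groupoids are second countable, locally compact and Hausdorff, and groupoids have a Haar system. We write $K^*(T)=K_*(C_0(T))$. If $Y$ is a space over $S$ and $C\subset S$, then $Y_C$ is the part of $Y$ above $C$.

For proper actions we refer to \cite[Section 2]{tu04}. In particular, the orbit space of a proper action is locally compact and Hausdorff, a groupoid acts properly on itself, and properness passes to images under proper equivariant surjections and to fibred products \cite[Propositions 2.12, 2.16, 2.19, 2.20]{tu04}. A $G$-map from a $G$-compact proper space to a proper $G$-space is a proper map.

A unitary representation is \emph{tempered} if it is weakly contained in the regular representation $\lambda$. The trivial representation is denoted by $\varepsilon$.

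\subsection{Topological $K$-theory}
Let $G$ be a groupoid with unit space $X$. For a $G$-compact proper $G$-space $Y$, put
$$k_*(Y)=KK^G_*(C_0(Y),C_0(X)),$$
where $KK^G$ is Le Gall's theory \cite{leg}. By definition \cite{bch,tu-hyp}, $\Ktop_*(G)$ is the inductive limit of the groups $k_*(Y)$ over the $G$-compact subsets of the universal proper $G$-space. The map $\mu_{\max}\colon\Ktop_*(G)\to K_*(C^*(G))$ is descent followed by the product with the projection defined by a cutoff function, and $\mu$ is its composition with $K_*(C^*(G))\to K_*(C^*_r(G))$. We use three known facts.

\begin{itemize}
\item[(K1)] Let $Y_1\subset Y_2\subset\cdots$ be $G$-compact proper spaces. Suppose that every $G$-compact proper space has a $G$-map to some $Y_n$, and that any two such maps become $G$-homotopic in some $Y_m$. Then $\Ktop_*(G)=\varinjlim k_*(Y_n)$. This is formal, because the $G$-compact subsets of the universal space have the same two properties.
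\item[(K2)] If $Y$ is the double mapping cylinder of $G$-maps $Y'\leftarrow Y_0\to Y''$ between $G$-compact proper spaces, there is a natural exact sequence
$$\cdots\to k_i(Y_0)\to k_i(Y')\oplus k_i(Y'')\to k_i(Y)\to k_{i-1}(Y_0)\to\cdots.$$
This is the usual consequence of the Puppe sequences of \cite{cs}, which hold in $KK^G$ with the same proof (compare \cite[Section 2]{mn}).
\item[(K3)] (Poincar\'e duality, \cite[(1.8) and Sections 6--7]{em}.) Let $Z\to X$ be a bundle of smooth manifolds with a proper, fibrewise smooth action of $G$, and let $TZ$ be its vertical tangent bundle. For every separable $G$-algebra $B$ there is an isomorphism, natural in $B$,
$$\varinjlim_Y KK^G_*(C_0(Y),B)\simeq K_*\bigl((C_0(TZ)\otimes_XB)\rtimes G\bigr),$$
where $Y$ runs over the $G$-compact subsets of $Z$.
\end{itemize}

\begin{lem}\label{lem:support}
Let $X\to S$ be a continuous, open, $G$-invariant map. Let $C\subset S$ be closed, with interior $O$, and let $Y$ be a $G$-space. Then the natural maps from $KK^G_*(C_0(Y_C),C_0(X_O))$ to
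$$KK^G_*(C_0(Y_C),C_0(X))\quad\mbox{and to}\quad KK^G_*(C_0(Y),C_0(X_O))$$
are isomorphisms.
\end{lem}

\begin{proof}
Taking the product with the identity of $C_0(Y_C)$ replaces any cycle for $(C_0(Y_C),C_0(X))$ by one on which $C_0(Y_C)$ acts non-degenerately. Its module is a continuous field of Hilbert spaces over $X$ whose fibres vanish outside $X_C$. The set of non-zero fibres is open, so it lies in the interior $X_O$ of $X_C$. Thus the module is a Hilbert $C_0(X_O)$-module. The same applies to homotopies, so the first map is bijective.

A $C_0(X)$-linear representation of $C_0(Y)$ on a Hilbert $C_0(X_O)$-module vanishes on $C_0(Y-Y_C)$. Hence the source and the target of the second map have the same cycles and the same homotopies.
\end{proof}

\subsection{Two pairs of Lie groups}
Let $L=SL_d(\R)$, and let $H\subset L$ be as in one of the following cases:
\begin{itemize}
\item[(A)] $d=3$ and $H=SL_2(\R)$, embedded in the upper left corner;
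\item[(B)] $d=7$ and $H=SO_0(4,3)$.
\end{itemize}
Statements which mention neither case hold in both. Let $K$ be a maximal compact subgroup of $H$. It is connected.

Choose a central division algebra $\Delta$ of degree $d$ over $\Q$. Since $d$ is odd, $\Delta\otimes\R\simeq M_d(\R)$. The elements of reduced norm $1$ in an order of $\Delta$ form a cocompact lattice $\Gamma\subset L$ \cite[Section 6.8]{mor}. Put $M=L/\Gamma$.

\begin{lem}\label{lem:free}
The group $H$ acts freely on $M$.
\end{lem}

\begin{proof}
If $\gamma\in\Gamma$ and $\gamma\ne1$, then $\gamma-1$ is invertible in $\Delta$. So no conjugate of $\gamma$ has the eigenvalue $1$. On the other hand, every $h\in H$ has this eigenvalue. This is clear in case (A). In case (B), $h^{-1}$ is conjugate to the transpose of $h$, whence $\det(h-1)=\det(1-h^{-1})=\det(1-h)=-\det(h-1)$.
\end{proof}

Let $V$ be an $\mathrm{Ad}(H)$-invariant complement of the Lie algebra of $H$ in that of $L$, and put
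$$L_0=V\rtimes H.$$
This is a connected, unimodular, non-amenable Lie group of dimension $d^2-1$, with maximal compact subgroup $K$. It is the identity component of a real algebraic group, hence it is of type I \cite{dix}.

\section{The groupoids $G_\tau$}\label{sec:groupoid}
\subsection{The deformation $\LL$}
Put $L_t=L$ for $0<t\le1$. The disjoint union $\LL$ of the groups $L_t$, $0\le t\le1$, is the deformation to the normal cone of $H$ in $L$ \cite{hs,ds}. It is a smooth bundle of Lie groups over $[0,1]$. Near the fibre $L_0$, local charts are given by
$$(v,h,t)\mapsto \exp(tv)h\in L_t\quad(t>0),\qquad (v,h,0)\mapsto (v,h)\in L_0.$$
It contains $H\times[0,1]$ as a closed bundle of subgroups. The map $\beta\colon\LL\to L$ which is the identity on $L_t$ for $t>0$ and sends $(v,h)\in L_0$ to $h$ is continuous. We fix a smooth family of Haar measures $d_tg$ on the groups $L_t$.

The next lemma says that the conjugates of $\Gamma$ go to infinity in $\LL$, uniformly, as $t\to0$.

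\begin{lem}\label{lem:escape}
For every compact set $Q\subset\LL$ there exists $\delta>0$ such that, for $0<t<\delta$, no element of $Q\cap L_t$ other than $1$ has a fixed point in $M$.
\end{lem}

\begin{proof}
Otherwise there are $t_n\to0$, $g_n\in Q\cap L_{t_n}$ and $m_n\in M$ with $g_n\ne1$ and $g_nm_n=m_n$. We may assume that $g_n\to(v,h)$ in $\LL$, and that $m_n=a_n\Gamma$ with $a_n\to a$ in $L$. Applying $\beta$, we see that $g_n\to h$ in $L$. Hence $h$ fixes $a\Gamma$, and $h=1$ by Lemma~\ref{lem:free}. The elements $a_n^{-1}g_na_n$ of the discrete group $\Gamma$ therefore tend to $1$, so $g_n=1$ for large $n$. This is a contradiction.
\end{proof}

\subsection{Construction of the groupoid}
Let $S$ be a space and $\tau\colon S\to[0,1]$ a continuous function. Put
$$U=\{\tau>0\},\qquad F=\{\tau=0\},\qquad T=\overline U,\qquad \partial U=T-U.$$
The function induced by $\tau$ on any space over $S$ is again denoted by $\tau$.

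Let $X=(U\times M)\amalg F$ be the quotient of $S\times M$ obtained by collapsing $\{x\}\times M$ to a point for each $x\in F$. It is locally compact and Hausdorff, the quotient map is proper, and the projection $X\to S$ is proper and open. The bundle $\LL$ acts on $S\times M$ through $\beta$, hence it acts continuously on $X$. Let
$$\tilde G=\{(u,g)\mid u\in X,\ g\in L_{\tau(u)}\},\qquad r(u,g)=u,\quad s(u,g)=g^{-1}u$$
be the groupoid of this action, with the Haar system given by the measures $d_tg$.

We define
$$G=G_\tau=(U\times M\times M)\amalg(F\times L_0).$$
Over a point of $U$ it is the pair groupoid of $M$, and over a point of $F$ it is the group $L_0$. Its unit space is $X$ and its orbit space is $S$. We give $G$ the quotient topology for the surjective morphism $q\colon\tilde G\to G$ which is the identity over $F$, and which over $U$ is
$$q((x,m),g)=(x,m,g^{-1}m).$$

\begin{prop}\label{prop:groupoid}
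The map $q$ is a local homeomorphism, and $G$ is a second countable, locally compact Hausdorff groupoid with a Haar system.
\end{prop}

\begin{proof}
Over $U$, the map $q$ is a covering map onto $U\times M\times M$ with its usual topology. The saturation of an open set $O\subset\tilde G$ is the union of $O$ and of the saturation of $O_U$. It is therefore open, and $q$ is an open map.

Two distinct elements with the same image have the form $(u,g)$ and $(u,g')$, where $\tau(u)>0$ and $g'g^{-1}$ fixes $u$. By Lemma~\ref{lem:escape}, for every compact $Q\subset\tilde G$ there exists $\delta>0$ such that
\begin{equation}\label{eq:injective}
q\mbox{ is injective on }Q\cap\{\tau<\delta\}.
\end{equation}
Thus $q$ is locally injective, hence a local homeomorphism.

Suppose that $a_n\to a$ and $b_n\to b$ in $\tilde G$, with $q(a_n)=q(b_n)$. If the limits lie over $U$, then $q(a)=q(b)$ because $G_U$ is Hausdorff. If they lie over $F$, then $a_n=b_n$ for large $n$ by (\ref{eq:injective}), so $a=b$. The equivalence relation defined by $q$ is thus open and has a closed graph, so $G$ is Hausdorff. The product and the inverse of $G$ are continuous, because $q$ and $q\times q\colon\tilde G^{(2)}\to G^{(2)}$ are open and surjective.

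For $t>0$, let $\nu_t$ be the invariant measure on $M$ for which the coverings $L_t\to M$, $g\mapsto g^{-1}m$, preserve the measure locally. It does not depend on $m$, since $L$ is unimodular. The measures $\nu_{\tau(x)}$ over $U$ and $d_0g$ over $F$ form a left invariant system of measures with full support. For $f\in C_c(\tilde G)$, put $(q_*f)(\gamma)=\sum_{q(a)=\gamma}f(a)$. A partition of unity shows that $q_*$ maps $C_c(\tilde G)$ onto $C_c(G)$. The integral of $q_*f$ over $G^u$ equals that of $f$ over $\tilde G^u$, so it is continuous in $u$.
\end{proof}

\begin{rem}\label{rem:nonH}
\rm The construction still makes sense with $H=L$ and $V=0$. It then gives a locally compact groupoid in the sense of \cite{tu04} which is not Hausdorff over $\partial U$. In the space $X'$ of \cite[Section 5]{tu04}, the units $(x,m)$ converge to the stabilizer of $m$, a conjugate of $\Gamma$, as $x$ tends to a point of $\partial U$. The deformation along $H$ sends these limit groups to infinity and makes the groupoid Hausdorff. We shall see that the constant functions on $L/\Gamma$ still leave a trace in the reduced $C^*$-algebra.
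\end{rem}

\section{The $C^*$-algebras of $G_\tau$}\label{sec:algebras}
\subsection{The full $C^*$-algebra}
Let $\omega$ be the natural representation of $L$ on $L^2(M)$, and let $\KK$ be the algebra of compact operators on $L^2(M)$. Let $p\in\KK$ be the projection onto the constants, and write $\omega=\varepsilon\oplus\omega^0$ accordingly. The measures $\nu_t$ are proportional, so we identify all the spaces $L^2(M,\nu_t)$ with $L^2(M)$.

The open invariant set $X_U$ gives an exact sequence
\begin{equation}\label{eq:full}
0\to I\to C^*(G)\to C_0(F,C^*(L_0))\to0,\qquad I=C^*(G_U)=C_0(U,\KK).
\end{equation}

\begin{prop}\label{prop:typeI}
The algebras $C^*(G)$ and $C^*_r(G)$ are of type I.
\end{prop}

\begin{proof}
The ideal and the quotient in (\ref{eq:full}) are of type I, and this property passes to extensions and to quotients.
\end{proof}

For $a\in C^*(G)$, denote by $a_x$ its restriction to the fibre over $x\in S$. Thus $a_x\in\KK$ if $x\in U$, and $a_x\in C^*(L_0)$ if $x\in F$. The function $x\mapsto a_x$ is norm continuous on $U$, and $\|a_x\|$ tends to $0$ at infinity in $S$. The image of $a$ in $C^*_r(G)$ is faithfully represented by the family of operators
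\begin{equation}\label{eq:fields}
a_x\quad(x\in U),\qquad \lambda(a_x)\quad(x\in F).
\end{equation}

Let $\psi\in C_c(S)$ and $f\in C_c(\LL)$, and write $f_t$ for the restriction of $f$ to $L_t$. Since $X\to S$ is proper, $\psi\otimes f$ defines an element of $C_c(\tilde G)$. We call $a=q_*(\psi\otimes f)$ an \emph{elementary} element. It satisfies
\begin{equation}\label{eq:elementary}
a_x=\psi(x)\,\omega(f_{\tau(x)})\quad(x\in U),\qquad a_x=\psi(x)f_0\quad(x\in F),
\end{equation}
where $\omega(f_t)=\int f_t(g)\omega(g)\,d_tg$. By (\ref{eq:full}), the elementary elements and $I$ span a dense subspace of $C^*(G)$.

\begin{lem}\label{lem:constants}
Let $a\in C^*(G)$, and let $x_n\in U$ converge to $x\in\partial U$. Then $pa_{x_n}p$ converges to $\varepsilon(a_x)p$.
\end{lem}

\begin{proof}
This is clear for $a\in I$. For elementary elements it follows from the continuity of $t\mapsto\int f_t\,d_tg$. The general case follows by density.
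\end{proof}

\subsection{Tempered representations}
In the rest of this section we are in case (A). The first assertion of the next lemma is classical; see \cite[Chapter V]{ht}.

\begin{lem}\label{lem:tempered}
\begin{itemize}
\item[{\rm(a)}] The restriction of $\omega^0$ to $H$ is tempered.
\item[{\rm(b)}] A unitary representation of $L_0$ whose restriction to $H$ is tempered is itself tempered.
\end{itemize}
\end{lem}

\begin{proof}
(a) Consider the subgroup $\R^2\rtimes H$ of $SL_3(\R)$. By Moore's ergodicity theorem, $\omega^0$ has no non-zero $\R^2$-invariant vector. The spectral measure of $\R^2$ is therefore carried by the complement of $0$ in the dual plane. This set is one $H$-orbit, with stabilizer isomorphic to $\R$. By the imprimitivity theorem, $\omega^0|_H$ is induced from this amenable subgroup, so it is tempered.

(b) The hypothesis passes to every irreducible representation weakly contained in the given one. So it suffices to treat an irreducible representation $\sigma$. The action of $H$ on the dual of $V$ is algebraic, hence its orbits are locally closed. By Mackey's theorem \cite[Chapter 6]{fol}, $\sigma$ is induced from a representation $\chi\otimes\sigma_0$ of $V\rtimes H_\chi$, where $\chi$ is a character of $V$ and $H_\chi$ is its stabilizer.

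If $H_\chi\ne H$, then $H_\chi$ has dimension at most $2$ and finitely many components. Then $V\rtimes H_\chi$ is amenable and $\sigma$ is tempered. If $H_\chi=H$, then $\chi$ extends to a character of $L_0$, and $\sigma_0=\sigma|_H$ is tempered. So $\sigma$ is weakly contained in $\chi\otimes L^2(L_0/V)$, which is tempered because $V$ is amenable.
\end{proof}

\begin{prop}\label{prop:limit}
For every $f\in C_c(\LL)$,
$$\limsup_{t\to0}\|\omega^0(f_t)\|\le\|\lambda(f_0)\|.$$
\end{prop}

\begin{proof}
Denote the left-hand side by $N(f)$. Then $N$ is a $C^*$-seminorm on the convolution algebra $C_c(\LL)$, and $N(f)\le\lim_{t\to0}\|f_t\|_1=\|f_0\|_1$. It thus descends to a $C^*$-seminorm on $C_c(L_0)$ which is bounded by the $L^1$-norm. Hence there is a unitary representation $\sigma$ of $L_0$ such that $N(f)=\|\sigma(f_0)\|$ for all $f$.

For $\varphi\in C_c(H)$, define $\varphi*f\in C_c(\LL)$ by $(\varphi*f)_t(g)=\int_H\varphi(h)f_t(h^{-1}g)\,dh$. For $t>0$ we have $\omega^0((\varphi*f)_t)=\omega^0(\varphi)\omega^0(f_t)$. By Lemma~\ref{lem:tempered}(a),
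$$\|\sigma(\varphi)\sigma(f_0)\|=N(\varphi*f)\le\|\varphi\|_{C^*_r(H)}\,\|f_0\|_1.$$
Letting $f_0$ run through an approximate unit, we get $\|\sigma(\varphi)\|\le\|\varphi\|_{C^*_r(H)}$. So $\sigma|_H$ is tempered, and $\sigma$ is tempered by Lemma~\ref{lem:tempered}(b).
\end{proof}

\subsection{The reduced $C^*$-algebra}
For $\varphi\in C_0(T)$, let $\varphi p$ be the family of operators which equals $\varphi(x)p$ for $x\in U$ and $0$ for $x\in F$. We regard $C^*_r(G)$ as an algebra of families of operators by (\ref{eq:fields}).

\begin{theo}\label{thm:reduced}
In case {\rm(A)}, the kernel $J$ of the surjection $C^*_r(G)\to C_0(F,C^*_r(L_0))$ is
$$J=C_0(U,\KK)+C_0(T)p.$$
The map $\varphi\mapsto\varphi p$ identifies $C_0(T)$ with a full corner of $J$.
\end{theo}

\begin{proof}
Let $a\in C^*(G)$, and let $x_n\in U$ converge to $x\in\partial U$. We claim that
\begin{equation}\label{eq:estimate}
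\limsup_{n\to\infty}\|a_{x_n}-\varepsilon(a_x)p\|\le\|\lambda(a_x)\|.
\end{equation}
Both sides are continuous in $a$, and they do not change when an element of $I$ is added to $a$. So we may assume that $a=\sum_kq_*(\psi_k\otimes f^k)$ is a finite sum of elementary elements. Put $f=\sum_k\psi_k(x)f^k$. By (\ref{eq:elementary}), $\|a_{x_n}-\omega(f_{\tau(x_n)})\|\to0$ and $a_x=f_0$. Since $\omega(f_t)=\varepsilon(f_t)p+\omega^0(f_t)$, the claim follows from Proposition~\ref{prop:limit}.

Suppose that the image of $a$ belongs to $J$, that is, $\lambda(a_x)=0$ for all $x\in F$. Let $\varphi\in C_0(T)$ be any function such that $\varphi(x)=\varepsilon(a_x)$ on $\partial U$. By (\ref{eq:estimate}), the function $x\mapsto a_x-\varphi(x)p$ on $U$ tends to $0$ at every point of $\partial U$. It also tends to $0$ at infinity in $S$, so it belongs to $C_0(U,\KK)$. This proves that $J\subset C_0(U,\KK)+C_0(T)p$.

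Conversely, let $\varphi\in C_0(T)$. Since $L_0$ is not amenable, there exists $b\in C^*(L_0)$ with $\lambda(b)=0$ and $\varepsilon(b)=1$. Extend $\varphi|_{\partial U}$ to a function $\psi\in C_0(F)$, and use (\ref{eq:full}) to lift $\psi\otimes b$ to $a\in C^*(G)$. The image of $a$ lies in $J$. By the preceding paragraph it differs from $\varphi p$ by an element of $C_0(U,\KK)\subset J$. Hence $\varphi p\in J$.

Finally, the constant family $p$ over $U$ is a multiplier of $J$, and $pJp=C_0(T)p$. This corner is isomorphic to $C_0(T)$ because $U$ is dense in $T$. The ideal which it generates contains $C_0(U,\KK)$, so it is full.
\end{proof}

\section{Proper actions of $G_\tau$}\label{sec:proper}
We return to cases (A) and (B). The groupoid $G_U$ is proper, and $G_F$ has the universal proper space $F\times L_0/K$. In this section we put these two facts together.

\subsection{The space $Z$}
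The group $K$ acts on $\tilde G$ by $(u,g)k=(u,gk)$. This action descends to $G$, where it is free by Lemma~\ref{lem:free} and commutes with left translations. Put
$$\tilde Z=\tilde G/K=X\times_{[0,1]}(\LL/K),\qquad Z=G/K.$$
Then $Z$ is a proper $G$-space, with momentum map induced by $r$, and
$$Z_U=X_U\times(K\backslash M),\qquad Z_F=F\times L_0/K.$$
Its orbit space is $K\backslash X$, which is proper over $S$. So the sets $Z_C$, for $C\subset S$ compact, are $G$-compact, and they are cofinal among the $G$-compact subsets of $Z$.

The map $\tilde Z\to Z$ is a surjective local homeomorphism, and on each fibre it is a covering $L_t/K\to Z_u$. Since $\LL/K\to[0,1]$ is a smooth submersion, $Z\to X$ is a bundle of smooth manifolds. The action of $G$ is fibrewise smooth, because it lifts locally to that of $\tilde G$ on $\tilde Z$.

Choose invariant Riemannian metrics on the spaces $L_t/K$ which depend smoothly on $t$. They descend to a $G$-invariant family of complete metrics on the fibres of $Z$. The fibrewise distance, written $\mathrm{dist}$, is continuous on $Z\times_XZ$. One sees this by lifting to $\tilde Z$, where the set of pairs at distance at most a given constant is proper over the first factor.

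The curvature of the fibres is uniformly bounded, by homogeneity and compactness of $[0,1]$. Their injectivity radius is uniformly bounded below. Indeed, by Lemma~\ref{lem:escape} the coverings $L_t/K\to Z_u$ are injective on all balls of radius $1$ when $t$ is small, while for $t$ bounded away from $0$ we have a compact family of metrics on the compact manifold $K\backslash M$.

We can therefore fix $\eta>0$ with the following property \cite{kar}. Every probability measure on a fibre of $Z$ whose support has diameter at most $\eta$ has a unique Riemannian centre of mass, and this point lies in every closed ball of radius at most $\eta$ which contains the support. By uniqueness, the centre of mass is $G$-equivariant and depends continuously on the fibre and on the measure. In particular, two $G$-maps into $Z$ which are everywhere at distance at most $\eta$ are $G$-homotopic.

For a $G$-space $Y$, let $Y_{<\delta}$ be the part where $\tau<\delta$. If $Y$ is $G$-compact, every invariant open set containing $Y_F$ contains $Y_{<\delta}$ for some $\delta>0$.

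\begin{lem}\label{lem:extension}
Let $Y$ be a $G$-compact proper space and $f\colon Y_F\to Z$ a $G$-map. There exist $\delta>0$ and a $G$-map $f'\colon Y_{<\delta}\to Z$ such that $\mathrm{dist}(f',f)\le\eta/4$ on $Y_F$.
\end{lem}

\begin{proof}
The $G$-space $W=Y\times_XZ$ is proper, so $W/G$ is locally compact and Hausdorff. The graph of $f$ has compact image in $W/G$, and it is disjoint from the closed invariant set
$$E=\{(y,z)\in W_F\mid \mathrm{dist}(z,f(y))\ge\eta/4\}.$$
So there is an invariant continuous function $\varphi\ge0$ on $W$ which equals $1$ on the graph, and whose support is $G$-compact and disjoint from $E$. The projection $\mathrm{supp}(\varphi)\to Y$ is proper.

Let $O$ be the set of $y\in Y$ such that $\varphi(y,\cdot)\ne0$ and such that the fibre of $\mathrm{supp}(\varphi)$ over $y$ has diameter less than $\eta$. The first condition is open because $W\to Y$ is an open map. The second is open by properness. Thus $O$ is an invariant open set containing $Y_F$, and it contains some $Y_{<\delta}$. For $y\in Y_{<\delta}$, let $f'(y)$ be the centre of mass of the probability measure proportional to $\varphi(y,z)\,d\mathrm{vol}(z)$. This map is continuous and equivariant. If $y\in Y_F$, the measure is supported in the ball of radius $\eta/4$ about $f(y)$, so $f'(y)$ lies in that ball.
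\end{proof}

\begin{lem}\label{lem:germ}
Let $Y$ be a $G$-compact proper space. For some $\delta>0$ there is a $G$-map $Y_{<\delta}\to Z$. Any two such maps become $G$-homotopic after decreasing $\delta$.
\end{lem}

\begin{proof}
The space $Y_F$ is a proper $L_0$-space, and a $G$-map $Y_F\to Z$ is the same thing as an $L_0$-map $Y_F\to L_0/K$. Since $L_0/K$ is the universal proper $L_0$-space \cite{abe,bch}, such a map exists and is unique up to homotopy. The first assertion now follows from Lemma~\ref{lem:extension}.

Given $f_0,f_1\colon Y_{<\delta}\to Z$, choose a homotopy between their restrictions to $Y_F$ and apply Lemma~\ref{lem:extension} to $Y\times[0,1]$. After decreasing $\delta$, we get a homotopy between maps $f'_0,f'_1\colon Y_{<\delta}\to Z$ such that $\mathrm{dist}(f'_i,f_i)\le\eta/4$ on $Y_F$. After decreasing $\delta$ again, $\mathrm{dist}(f'_i,f_i)<\eta$ on $Y_{<\delta}$, and then $f'_i$ is homotopic to $f_i$.
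\end{proof}

\subsection{The spaces $Y_n$}
Let $(S_n)$ be an increasing sequence of compact sets whose interiors cover $S$, and put $C_n=S_n\cap\{\tau\ge1/n\}$. The interiors of the $C_n$ cover $U$. Let $Y_n$ be the double mapping cylinder of
$$Z_{S_n}\leftarrow Z_{C_n}\to X_{C_n}.$$
Its points are the pairs $(z,a)\in Z_{S_n}\times[0,1]$ such that $a=0$ or $z\in Z_{C_n}$, where $(z,1)$ is identified with the image of $z$ in $X$. Since $Z_{C_n}\to X_{C_n}$ is a proper surjection, $Y_n$ is a $G$-compact proper space. Moreover $Y_n\subset Y_{n+1}$.

\begin{prop}\label{prop:cofinal}
We have $\Ktop_*(G)=\varinjlim k_*(Y_n)$.
\end{prop}

\begin{proof}
We check the hypotheses of (K1). For $\delta>0$, let $a_\delta\colon[0,1]\to[0,1]$ be a continuous function with $a_\delta(t)=0$ for $t\le\delta/3$ and $a_\delta(t)=1$ for $t\ge2\delta/3$. Let $Y$ be a $G$-compact proper space. To a $G$-map $f\colon Y_{<\delta}\to Z$ we associate the map
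$$[f,\delta]\colon y\mapsto(f(y),a_\delta(\tau(y))).$$
It is defined on all of $Y$, since the first coordinate is irrelevant where the second equals $1$. It is a $G$-map into $Y_n$ for large $n$. Up to homotopy in a larger $Y_m$, it does not change when $f$ is deformed by a homotopy. Nor does it change when $\delta$ is replaced by $\delta'<\delta$, as one sees by interpolating linearly between $a_\delta$ and $a_{\delta'}$. By Lemma~\ref{lem:germ}, maps of the form $[f,\delta]$ exist and any two become homotopic.

It remains to deform an arbitrary $G$-map $Y\to Y_n$ to this form. Put $\delta=1/n$. The restriction of the map to $Y_{<\delta}$ is a map $f$ into $Z$. The homotopy
$$Y_n\times[0,1]\to Y_{3n},\qquad((z,a),b)\mapsto\bigl(z,\ a+b(1-a)\,a_\delta(\tau(z))\bigr)$$
deforms the given map to $[f,\delta]$.
\end{proof}

\subsection{Computation of $\Ktop$}
Put $D=C_0(TZ)\rtimes G$. For $O\subset S$ open, let $D_O$ be the ideal $C_0(TZ_O)\rtimes G$. From the description of $Z_U$ and $Z_F$ we get
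\begin{equation}\label{eq:D}
D_U\simeq C_0(U)\otimes C_0(T(K\backslash M))\otimes\KK,\qquad D/D_U\simeq C_0(F)\otimes D_0,
\end{equation}
where $D_0=C_0(T(L_0/K))\rtimes L_0$.

\begin{theo}\label{thm:top}
There is an exact sequence
$$\cdots\to K_i(D_U)\to K^i(U)\oplus K_i(D)\to\Ktop_i(G)\to K_{i-1}(D_U)\to\cdots$$
in which the component $K_i(D_U)\to K_i(D)$ is, up to sign, induced by the inclusion. If $j$ denotes the component $K^i(U)\to\Ktop_i(G)$, then $\mu_{\max}\circ j$ is induced by the homomorphism $C_0(U)\to C^*(G)$, $\varphi\mapsto\varphi p$.
\end{theo}

\begin{proof}
Let $C\subset S$ be compact, with interior $O$. By Lemma~\ref{lem:support}, for every compact $C'\supset C$,
$$k_*(Z_C)\simeq KK^G_*(C_0(Z_{C'}),C_0(X_O)).$$
Passing to the limit over $C'$ and applying (K3) with $B=C_0(X_O)$, we get $k_*(Z_C)\simeq K_*(D_O)$. By naturality in $B$, an inclusion of compact sets corresponds to the inclusion of the associated ideals. Hence
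$$\varinjlim k_*(Z_{C_n})=K_*(D_U),\qquad\varinjlim k_*(Z_{S_n})=K_*(D),$$
and the map between these limits is induced by $D_U\subset D$.

Suppose now that $C\subset U$. Then $G_C=C\times M\times M$ is Morita equivalent to the space $C$. By Lemma~\ref{lem:support} and the Morita invariance of equivariant $KK$-theory \cite{leg},
$$k_*(X_C)\simeq KK^{G_C}_*(C(X_C),C_0(X_O))\simeq KK^C_*(C(C),C_0(O))=K^*(O).$$
Under these identifications, descent is the tensor product with $\KK$. A cutoff function on $X_C$ may be chosen constant along $M$, and the associated projection of $C^*(G_C)=C(C,\KK)$ is then $p$. So the assembly map on $k_*(X_C)$ is induced by $\varphi\mapsto\varphi p$. In the limit, $\varinjlim k_*(X_{C_n})=K^*(U)$.

The required sequence is the inductive limit of the sequences (K2) for the spaces $Y_n$, by Proposition~\ref{prop:cofinal}.
\end{proof}

\section{The assembly map}\label{sec:assembly}
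\subsection{Groupoids with prescribed assembly map}

\begin{theo}\label{thm:main}
Let $A_*$ and $B_*$ be countable $\Z/2$-graded abelian groups, and let $\theta\colon A_*\to B_*$ be a homomorphism of degree $0$. There exists a second countable, locally compact Hausdorff groupoid $G$ with Haar system such that
\begin{itemize}
\item[{\rm(a)}] $C^*(G)$ and $C^*_r(G)$ are of type I;
\item[{\rm(b)}] the orbit space is a locally closed subset of a Euclidean space, the orbits are compact, and every isotropy group is trivial or isomorphic to the connected Lie group $L_0=\R^5\rtimes SL_2(\R)$ of case {\rm(A)};
\item[{\rm(c)}] there are isomorphisms $\Ktop_*(G)\simeq A_*$ and $K_*(C^*_r(G))\simeq B_*$ which identify $\mu$ with $\theta$.
\end{itemize}
\end{theo}

\begin{coro}
Neither rational injectivity nor rational surjectivity of $\mu$ follows from the nuclearity of $C^*(G)$. For instance, there is a Hausdorff groupoid with type I $C^*$-algebra such that $\Ktop_0(G)=\Q$ and $K_*(C^*_r(G))=0$, and there is one such that $\Ktop_*(G)=0$ and $K_0(C^*_r(G))=\Q$.
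\end{coro}

By (b) and \cite{cen}, the restriction of each of these groupoids to any one orbit satisfies the Baum--Connes conjecture. We deduce Theorem~\ref{thm:main} from the following two statements.

\begin{prop}\label{prop:comparison}
In case {\rm(A)}, suppose that $F$ is homeomorphic to $F'\times[0,1)$ for some space $F'$. Then the assembly map of $G_\tau$ is isomorphic to the map $K^*(U)\to K^*(T)$ induced by the inclusion $C_0(U)\subset C_0(T)$.
\end{prop}

\begin{proof}
The algebra $C_0(F)$ is contractible. By (\ref{eq:D}), the map $K_*(D_U)\to K_*(D)$ is therefore an isomorphism. The exact sequence of Theorem~\ref{thm:top} then shows that $j\colon K^*(U)\to\Ktop_*(G)$ is an isomorphism.

In the same way, $K_*(J)\to K_*(C^*_r(G))$ is an isomorphism. By Theorem~\ref{thm:reduced}, the map $\varphi\mapsto\varphi p$ thus induces an isomorphism $K^*(T)\to K_*(C^*_r(G))$. By Theorem~\ref{thm:top}, its composition with $K^*(U)\to K^*(T)$ is $\mu\circ j$.
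\end{proof}

\begin{lem}\label{lem:realization}
Let $\theta$ be as in Theorem~\ref{thm:main}. There exist a locally closed subset $T$ of a Euclidean space and a dense open subset $U\subset T$ such that $K^*(U)\to K^*(T)$ is isomorphic to $\theta$.
\end{lem}

\begin{proof}
In this proof, $K_*$ of a space denotes $K$-homology with compact supports, and $\tilde K_*$ is its reduced version. Let $P$ be the wedge of a Moore space of $A_0$ in degree $2$ and a Moore space of $A_1$ in degree $3$. Define $Q$ in the same way from $B_*$. Then $\tilde K_*(P)=A_*$ and $\tilde K_*(Q)=B_*$, and $\theta$ is induced by a continuous map $f\colon P\to Q$. A countable CW-complex of finite dimension is homotopy equivalent to an open subset of a Euclidean space. So we may assume that $P\subset\R^{2a}$ and $Q\subset\R^{2b}$ are open.

Let $\kappa(y)$ be the minimum of $1$ and of the distance from $f(y)$ to $\R^{2b}-Q$. Put $n=2a+2b$, and consider the open subsets of $\R^n$
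$$U_0=\{(y,z)\in P\times\R^{2b}\mid |z-f(y)|<\kappa(y)\}\ \subset\ T_0=\R^{2a}\times Q.$$
The maps $P\to U_0$, $y\mapsto(y,f(y))$, and $T_0\to Q$ are homotopy equivalences. They identify the inclusion $U_0\subset T_0$ with $f$.

For a non-empty open set $O\subset\R^n$, Poincar\'e duality gives $K^i(O)\simeq K_i(O)$, naturally with respect to open inclusions. Let
$$O^\sharp=(O\times\{0\})\cup(\R^n\times(0,1)),$$
an open subset of $\R^n\times[0,1)$. In the six-term sequence of the closed subset $O\times\{0\}$ of $O^\sharp$, the boundary map is the map $K^i(O)\to K^i(\R^n)$ induced by the inclusion. It corresponds to the surjection $K_i(O)\to K_i(\mathrm{point})$. Hence $K^i(O^\sharp)\simeq\tilde K_i(O)$, naturally in $O$. The sets $U=U_0^\sharp$ and $T=T_0^\sharp$ have the required properties; $U$ is dense because it contains $\R^n\times(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
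Let $U\subset T$ be given by Lemma~\ref{lem:realization}. Put
$$S=(T\times\{0\})\cup((T-U)\times[0,1)),$$
a closed subset of $T\times[0,1)$. Let $\tau(x,a)$ be the minimum of $1$ and of the distance from $x$ to $T-U$. Then $\{\tau>0\}=U\times\{0\}$, its closure is $T\times\{0\}$, and $F=(T-U)\times[0,1)$. Take $G=G_\tau$ in case (A). Assertion (a) is Proposition~\ref{prop:typeI}, (b) holds by construction, and (c) is Proposition~\ref{prop:comparison}.
\end{proof}

\begin{rem}
\rm In case (A), Theorem~\ref{thm:reduced} shows that the sequence
$$0\to C^*_r(G_U)\to C^*_r(G)\to C^*_r(G_F)\to0$$
has homology $C_0(\partial U)$ in the middle. So a groupoid with type I $C^*$-algebra need not be inner exact.
\end{rem}

\subsection{Other completions}
By an \emph{intermediate completion} we mean a $C^*$-algebra $B$ together with surjections $C^*(G)\to B\to C^*_r(G)$ whose composition is the canonical one. Its assembly map is the composition of $\mu_{\max}$ with $K_*(C^*(G))\to K_*(B)$.

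\begin{theo}\label{thm:full}
In case {\rm(B)}, let $G$ and $G'$ be the groupoids associated with $S=[0,1]$ and $S=[0,1)$ respectively, where $\tau(x)=x$. Their $C^*$-algebras are of type I, and for all intermediate completions
\begin{itemize}
\item[{\rm(a)}] the assembly map of $G$ is not rationally surjective;
\item[{\rm(b)}] the assembly map of $G'$ is not rationally injective.
\end{itemize}
Both failures occur for $G\amalg G'$.
\end{theo}

The unit space of $G$ is the cone over $M$, and the only non-trivial isotropy group is at the apex. The proof uses two properties of that group.

\begin{lem}\label{lem:caseB}
In case {\rm(B)}, the group $L_0$ has property {\rm(T)}, and $K_0(D_0)=0$.
\end{lem}

\begin{proof}
The group $H$ is simple of real rank $3$, so it has property (T) \cite{bhv}. A representation of $L_0$ with almost invariant vectors therefore has an $H$-invariant unit vector $\xi$. The spectral measure of $\xi$ is an $H$-invariant probability measure on the dual $V^*$. Under a unipotent one-parameter subgroup, every point of $V^*$ is fixed or goes to infinity. By Poincar\'e recurrence the measure is carried by the fixed points. Since $H$ is generated by finitely many such subgroups, the measure is carried by the $H$-fixed vectors. But $H$ acts absolutely irreducibly on $\R^7$, so it fixes no non-zero vector of $\mathfrak{sl}_7(\R)$, and hence none of $V^*$. Thus $\xi$ is $V$-invariant.

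The algebra $D_0$ is Morita equivalent to $C_0(E)\rtimes K$, where $E$ is the tangent space of $L_0/K$ at the origin. Here $K=SO(4)\times SO(3)$, so $\dim E=48-9=39$. As $K$ is connected, it has a double cover $\tilde K$ for which $E$ is a spin representation. Then $K_0(C_0(E)\rtimes K)$ is a direct summand of $K_0(C_0(E)\rtimes\tilde K)$. By the Thom isomorphism, the latter group is $K_1(C^*(\tilde K))=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
The algebras are of type I by Proposition~\ref{prop:typeI}. By Lemma~\ref{lem:caseB}, there is a Kazhdan projection $e_0\in C^*(L_0)$; it satisfies $\varepsilon(e_0)=1$. Lift it to a self-adjoint element $a\in C^*(G)$. Then $a^2-a$ belongs to $I=C_0((0,1],\KK)$, so there is $t_0>0$ such that $\|a_t^2-a_t\|\le1/8$ for $0<t\le t_0$. Adding an element of $I$, we may assume that $a_t=a_{t_0}$ for $t\ge t_0$. Now $\|a^2-a\|\le1/8$, and functional calculus gives a projection $e\in C^*(G)$ which lifts $e_0$. The projections $e_t\in\KK$, $0<t\le1$, depend continuously on $t$, so they have a constant rank $k$. By Lemma~\ref{lem:constants}, $pe_tp\to p$ as $t\to0$. Hence $k\ge1$.

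Let us prove (a). Here $U=(0,1]$, so $K^*(U)=0$ and $K_*(D_U)=0$ by (\ref{eq:D}). By Theorem~\ref{thm:top} and Lemma~\ref{lem:caseB},
$$\Ktop_0(G)\simeq K_0(D)\simeq K_0(D_0)=0.$$
Evaluation at $1$ factors through $C^*_r(G)$, and it sends $[e]$ to $k\in\Z=K_0(\KK)$. So $[e]$ has infinite order in the $K$-theory of every intermediate completion.

Let us prove (b). Here $U=(0,1)$; let $b$ be a generator of $K^1(U)=\Z$. Since $K_0(D_0)=0$, the map $K_1(D_U)\to K_1(D)$ for $G'$ is injective. If $j(nb)=0$, then by Theorem~\ref{thm:top} the pair $(nb,0)$ comes from an element of $K_1(D_U)$ which vanishes in $K_1(D)$. That element is $0$, so $n=0$. Thus $j(b)$ has infinite order in $\Ktop_1(G')$.

Evaluation at $1$ gives an extension
$$0\to C^*(G')\to C^*(G)\to\KK\to0,$$
which contains the extension $0\to C_0((0,1),\KK)\to C_0((0,1],\KK)\to\KK\to0$. By naturality and Theorem~\ref{thm:top}, its boundary map sends $[p]$ to $\pm\mu_{\max}(j(b))$. The class $k[p]$ lifts to $[e]$, so its boundary is zero. Therefore $\mu_{\max}(k\,j(b))=0$, and the same holds in every intermediate completion.
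\end{proof}

\end{document}
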